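\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Conf{\operatorname{Conf}}
\def\diag{\operatorname{diag}}
\def\vol{\operatorname{vol}}
\def\OO{{\sf O}}
\def\SL{{\sf SL}}
\def\Cu{{\sf C}}
\def\Sch{{\sf S}}

\title[Uniformly essential conformal actions]{Uniformly essential conformal actions on compact Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We study the Lorentzian Lichnerowicz conjecture for $C^\infty$ metrics and arbitrary groups, in every dimension $n\geq3$. We show that if a compact Lorentzian manifold has no conformally flat open subset, then every compact set of conformal transformations preserves a metric of the conformal class up to an arbitrarily small error. Moreover, a closed group of conformal transformations of such a manifold has bounded distortion, unless it is parabolic along a compact invariant set. In higher signature the first statement fails, even for simple Lie groups.

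\tableofcontents

\section{Introduction}

A group of conformal transformations of a pseudo-Riemannian manifold $(M,g)$ is \emph{essential} if it preserves no metric in the conformal class $[g]$. Ferrand and Obata \cite{Fe,Ob} proved that the round sphere is the only compact Riemannian manifold with an essential conformal group. D'Ambra and Gromov \cite{DG} asked whether, in any signature, a compact manifold with an essential conformal group is conformally flat. Frances \cite{Fr15} gave counterexamples in every signature $(p,q)$ with $p,q\geq2$. The remaining case is known as the Lorentzian Lichnerowicz conjecture. Compactness is needed there \cite{Al}, and the conformally flat essential examples have infinitely many topological types \cite{Fr05}.

The known results towards the conjecture rest on hypotheses of three kinds. The first is homogeneity. Belraouti, Deffaf and Zeghib \cite{BDZ}, continuing \cite{BDRZ}, treat transitive actions of semisimple groups in any signature. Lorentzian manifolds which are locally conformally homogeneous are studied in \cite{Me,LMZ}. The second is the presence of a large connected group. Pecastaing proved the conjecture for essential actions of simple Lie groups \cite{Pe18}, and obtained a conformally flat open subset for essential actions of certain solvable ones \cite{Pe23}. The third is real-analyticity. In that setting, Frances and Melnick \cite{FM23} treated three-manifolds with an essential connected group, and Melnick and Pecastaing \cite{MP} treated manifolds with finite fundamental group. The result closest to ours is due to Dumitrescu, Frances, Melnick, Pecastaing and Zeghib \cite{DFMPZ}: on a compact analytic Lorentzian manifold which is not conformally flat, a conformal vector field has no distortion at its zeros.

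We make none of these hypotheses. Metrics are $C^\infty$, and the group may be discrete and have no periodic point. For $f$ in the conformal group $\Conf(M,g)$, write $f^*g=\lambda_f^2\,g$, and call the positive function $\lambda_f$ the \emph{distortion} of $f$. We say that $f$ is an \emph{$\varepsilon$-isometry} of $g$ if $|\log\lambda_f|\leq\varepsilon$ everywhere. We call a group $G\subset\Conf(M,g)$ \emph{uniformly essential} if there are a compact subset $S\subset G$ and $\varepsilon>0$ such that no metric of $[g]$ makes all the elements of $S$ $\varepsilon$-isometries. This holds, for instance, if some $f\in G$ has a fixed point $x$ with $\lambda_f(x)\neq1$. In particular, the conformal group of a compact Riemannian manifold is essential if and only if it is uniformly essential.

Our main result is the following. The \emph{flat locus} of $M$ is the union of its conformally flat open subsets.

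\begin{theo}\label{main}
Let $(M,g)$ be a compact, connected, smooth Lorentzian manifold of dimension $n\geq3$. If $\Conf(M,g)$ is uniformly essential, then a non-empty open subset of $M$ is conformally flat.

Moreover, if $f\in\Conf(M,g)$ and $\mu$ is an ergodic $f$-invariant probability measure with $\int\log\lambda_f\,d\mu\neq0$, then $\mu$ is supported in the closure of the flat locus.
\end{theo}

The second theorem restricts the slower ways in which the distortion might degenerate. Norms refer to any auxiliary Riemannian metric.

\begin{theo}\label{second}
Let $(M,g)$ be a compact, connected, smooth Lorentzian manifold of dimension $n\geq3$ whose flat locus is empty.
\begin{enumerate}
\item For every $R$, the set $\{f\in\Conf(M,g):\min_{x\in M}\|D_xf\|\leq R\}$ is compact.
\item Let $G$ be a closed subgroup of $\Conf(M,g)$ whose distortions $\lambda_f$ are not uniformly bounded. Then $G$ preserves a non-empty compact set $Z\subset M$ and a continuous lightlike line field along $Z$, and
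\[
\sup_{f\in S^k}\ \sup_{x\in Z}\ \big|\log\|D_xf\|\big|=o(k)
\]
for every compact subset $S\subset G$. Furthermore, every finitely generated discrete subgroup of $G$ has subexponential growth.
\end{enumerate}
\end{theo}

When the distortions are uniformly bounded, $G$ preserves the measurable metric $(\sup_{f\in G}\lambda_f)^2g$, which is uniformly equivalent to $g$. A connected analytic manifold with non-empty flat locus is conformally flat, so we also obtain the following.

\begin{cor}\label{analytic}
Let $M$ be a compact, connected, real-analytic Lorentzian manifold of dimension $n\geq3$. If its conformal group is uniformly essential, and in particular if some conformal transformation has a fixed point with distortion different from $1$, then $M$ is conformally flat.
\end{cor}

Applied to the flow of a vector field, this contains the result of \cite{DFMPZ} quoted above. We stress that the full conjecture is not proved here. For smooth metrics we obtain conformal flatness only on an open subset. We also do not exclude the parabolic situation of Theorem~\ref{second}(2), nor do we show that a group with bounded distortion preserves a smooth metric.

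The Lorentzian hypothesis is necessary, even for simple Lie groups. In particular, transitivity cannot be removed from the theorem of \cite{BDZ}.

\begin{prop}\label{examples}
Let $2\leq p\leq q$. There is an analytic conformal structure of signature $(p,q)$ on $\mathbb S^1\times\mathbb S^{p+q-1}$, with nowhere vanishing Weyl tensor, which admits uniformly essential actions of $\SL(2,\R)$ and of every connected non-compact simple subgroup of $\OO(p-2,q-2)$.
\end{prop}

Our method is a conformal version of Zeghib's approximate stability \cite{Ze}. He showed that a divergent sequence of \emph{isometries} of a compact Lorentzian manifold has a subsequence whose most contracted directions converge to a continuous lightlike line field; see also \cite{Fr21}. For conformal maps this is false in general, as the Einstein universe shows. We prove that it is true outside the closure of the flat locus, with no bound on the distortion. We then compare two limit fields. Where they differ, the conformal curvature defines an invariant density which is positive on a dense set. Degeneration of the distortion would make this density vanish on a hypersurface, and one of the two fields would then spread the vanishing to an open set. Our use of the Cartan connection to compare conformal maps with M\"obius transformations follows Frances \cite{Fr12}.

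\subsection{Organization of the article}
Section~\ref{prelim} collects the facts we need on conformal maps and conformal curvature. Section~\ref{hopf} contains the examples of Proposition~\ref{examples}. In Section~\ref{divergent} we obtain a normal form for divergent sequences of conformal transformations. It is used in Section~\ref{fields} to construct the limit line fields. The two theorems are proved in Section~\ref{flatness}.

\section{Preliminaries}\label{prelim}

Except in Section~\ref{hopf}, $(M,g)$ is a compact, connected, smooth Lorentzian manifold of dimension $n\geq3$, with Levi-Civita connection $\nabla$. We fix a smooth timelike line field, and denote by $T$ a local section of it with $g(T,T)=-1$. Norms, lengths and distances on $M$ refer to the Riemannian metric $g+2g(T,\cdot)^2$. We write $f_k\to\infty$ when $(f_k)$ leaves every compact subset of the Lie group $\Conf(M,g)$. The letters $c,C$ denote positive constants which may change from line to line.

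\subsection{Singular values}
We write the points of $\R^n$ as $z=z_+e_++z_0+z_-e_-$, with $z_0\in\R^{n-2}$. We endow $\R^n$ with its Euclidean norm $|\cdot|$ and with the Lorentzian form
\[
q(z)=\langle z,z\rangle=|z_0|^2-2z_+z_-.
\]
A \emph{frame} at $x$ is a linear isometry $(\R^n,q)\to(T_xM,g)$, regarded as a basis $(e_+,e_1,\dots,e_{n-2},e_-)$. It is \emph{adapted} if $e_++e_-=\pm\sqrt2\,T$. Adapted frames are orthonormal for the Riemannian metric, and they form a compact bundle.

Let $f\in\Conf(M,g)$ and $x\in M$. By the Cartan decomposition of $\OO(1,n-1)$, there are adapted frames at $x$ and $f(x)$ in which $D_xf$ is
\begin{equation}\label{svd}
L=\diag(\alpha,\lambda,\dots,\lambda,\beta),\qquad \alpha\geq\lambda\geq\beta>0,\qquad\alpha\beta=\lambda^2.
\end{equation}
Here $\lambda=\lambda_f(x)$, $\alpha=\alpha_f(x)=\|D_xf\|$ and $\beta=\beta_f(x)=\|(D_xf)^{-1}\|^{-1}$. When $\alpha>\beta$, the lightlike lines $\R e_+$ and $\R e_-$ of $T_xM$ are well defined. We denote the most contracted one by $\ell_f(x)=\R e_-$.

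Since $\int_M\lambda_f^n\,d\vol=\vol(M)$, every closed ball $D\subset M$ satisfies
\begin{equation}\label{volume}
\min_D\lambda_f\leq\big(\vol(M)/\vol(D)\big)^{1/n}\qquad\text{for all } f\in\Conf(M,g).
\end{equation}

\subsection{Transformation laws}
Put $u=u_f=\log\lambda_f$, and let $\Sch$ be the Schouten tensor of $g$. The usual formulas for a conformal change of metric give
\begin{align}
(\nabla_XDf)(Y)&=Df\big(du(X)Y+du(Y)X-g(X,Y)\nabla u\big),\label{law1}\\
\nabla du&=\Sch-f^*\Sch+du\otimes du-\tfrac12g(\nabla u,\nabla u)\,g.\label{law2}
\end{align}
In particular, $f$ preserves unparametrized lightlike geodesics.

\begin{lemm}\label{ode}
The following hold with constants independent of $f\in\Conf(M,g)$.
\begin{enumerate}
\item For every $K$ there are $r,K'>0$ such that, if $Df$ and $du$ have norm at most $K$ at $x$, then $Df$, $du$, $\nabla Df$ and $\nabla du$ have norm at most $K'$ on the ball $B(x,r)$.
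\item For all $K,r>0$ there is $K'$ such that, if $\eta:[-r,r]\to M$ is an affinely parametrized lightlike geodesic with $|\eta'|\leq K$ and $|Df(\eta')|\leq K$, then $|du(\eta'(0))|\leq K'$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{law1} and \eqref{law2}, along a curve of unit speed the function $y=\|Df\|+|du|$ satisfies $|y'|\leq C(1+y)^2$. This gives (1). In (2), the function $y=du(\eta')$ satisfies $|y'-y^2|\leq CK^2$ by \eqref{law2}. If $|y(0)|$ were too large, $y$ would blow up inside $[-r,r]$.
\end{proof}

\subsection{M\"obius transformations}
We regard $(\R^n,q)$ as an open subset of the Einstein universe. Let $P$ be the stabilizer of $0$ in the conformal group ${\sf PO}(2,n)$ of the latter. The elements of $P$ are the maps $L\tau_a$, where $L$ is linear and conformal, $a\in\R^n$, and
\[
\tau_a(z)=\frac{z+q(z)a}{\Delta_a(z)},\qquad \Delta_a(z)=1+2\langle a,z\rangle+q(a)q(z).
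\]
The distortion of $\tau_a$ is $1/|\Delta_a|$. We have $\tau_a\tau_{a'}=\tau_{a+a'}$, and $L\tau_aL^{-1}=\tau_{La/\lambda^2}$ if $L$ has distortion $\lambda$. Finally,
\begin{equation}\label{dtau}
D_z\tau_a(\zeta)=\frac{\zeta+2\langle z,\zeta\rangle a}{\Delta_a(z)}-\frac{2\langle a,\zeta\rangle+2q(a)\langle z,\zeta\rangle}{\Delta_a(z)^2}\,\big(z+q(z)a\big).
\end{equation}

\begin{lemm}\label{cone}
For every $c>0$ there is $C$ with the following property. If
\[
\langle a,z\rangle\geq c|a||z|\qquad\text{and}\qquad q(a)q(z)\geq c|q(a)||z|^2,
\]
then $\Delta_a\geq1$ and $\|D\tau_a\|\leq C$ along the segment $[0,z]$.
\end{lemm}

\begin{proof}
The hypotheses hold at every point of the segment, so it is enough to work at $z$. Put $s=|a||z|$ and $t=|q(a)||z|^2$. Then $\Delta:=\Delta_a(z)\geq1+2cs+ct$. By \eqref{dtau}, $\|D_z\tau_a\|\leq(1+2s)/\Delta+2(s+t)(1+s)/\Delta^2$, which is bounded in terms of $c$.
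\end{proof}

\subsection{Cartan connection}
We use the following standard facts; see \cite[Chapter~IV]{Ko} and \cite[Section~1.6]{CS}. The conformal structure defines a principal $P$-bundle $\pi:\mathcal B\to M$ of second order frames, with a Cartan connection $\omega$ taking values in $\mathfrak{so}(2,n)=\R^n\oplus\mathfrak p$. Here $\R^n$ is the subalgebra of translations. The group $\Conf(M,g)$ acts on $\mathcal B$ by bundle automorphisms preserving $\omega$, and each orbit map $f\mapsto f(b)$ is a closed embedding.

Normal coordinates for $g$ lift every frame to a point of $\mathcal B$. If $b,b'$ are the lifts of the adapted frames in \eqref{svd}, then comparing $2$-jets gives
\begin{equation}\label{holonomy}
f(b)=b'\cdot L\tau_a,\qquad\text{where } d_xu_f=-2\langle a,\cdot\rangle.
\end{equation}

Let $b\in\mathcal B$, and let $\gamma:[0,1]\to\R^n$ be a smooth curve starting at $0$. Let $\hat\gamma_b$ be the solution of $\omega(\hat\gamma_b')=\gamma'$, $\hat\gamma_b(0)=b$, and put $\gamma_b=\pi\circ\hat\gamma_b$. When $\gamma(s)=sz$, we write $E_b(z)=\gamma_b(1)$. The map $(b,z)\mapsto E_b(z)$ is smooth, and $D_0E_b$ is the linear frame underlying $b$. Thus $E_b$ is a local diffeomorphism near $0$.

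\begin{lemm}\label{develop}
Let $\mathcal K\subset\mathcal B$ be compact. There are $r,K>0$ with the following properties. If $b\in\mathcal K$ and $\gamma$ has length $l\leq r$, then $\gamma_b$ is defined on $[0,1]$ and has length at most $Kl$.

Suppose moreover that $f(b)=b'\cdot p$, with $f\in\Conf(M,g)$, $b'\in\mathcal K$ and $p\in P$, and that $p\circ\gamma$ is a curve of $\R^n$ of length at most $r$. Then $f\circ\gamma_b=(p\circ\gamma)_{b'}$. The singular values of $Df$ at $\gamma_b(1)$ agree with those of $Dp$ at $\gamma(1)$ up to factors in $[1/K,K]$.
\end{lemm}

\begin{proof}
For small $r$, the curves $\hat\gamma_b$ stay in a fixed compact neighborhood of $\mathcal K$. This gives the first assertion. Let $t_z$ be the translation by $z$, and put $\sigma=p\circ\gamma$ and $p_s=t_{\sigma(s)}^{-1}\,p\,t_{\gamma(s)}\in P$. The value of $\omega$ on the velocity of $\hat\sigma_{b'}(s)\cdot p_s$ is the left logarithmic derivative of $t_{\sigma(s)}p_s=p\,t_{\gamma(s)}$, which is $\gamma'(s)$. Hence $f(\hat\gamma_b(s))=\hat\sigma_{b'}(s)\cdot p_s$. Since $D_0p_1=D_{\gamma(1)}p$, and $\hat\gamma_b(1)$ and $\hat\sigma_{b'}(1)$ lie in a fixed compact set, the lemma follows.
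\end{proof}

\subsection{Conformal curvature}
Let $\Cu$ be the Weyl tensor if $n\geq4$ and the Cotton tensor if $n=3$, with all indices lowered. An open set is conformally flat if and only if $\Cu$ vanishes on it. We denote by $\Omega$ the complement of the closure of the flat locus. It is open and invariant under $\Conf(M,g)$, and $\Cu\neq0$ on a dense subset of $\Omega$. With $\kappa=2$ if $n\geq4$ and $\kappa=3$ if $n=3$, conformal invariance reads
\begin{equation}\label{curv}
\Cu_x=\lambda_f(x)^\kappa\,\big(\lambda_f(x)^{-1}D_xf\big)^*\,\Cu_{f(x)}.
\end{equation}

Define $\rho(x)^\kappa$ to be the infimum, over all frames at $x$, of the Euclidean norm of the components of $\Cu_x$. The function $\rho\geq0$ is bounded and upper semicontinuous, and \eqref{curv} gives
\begin{equation}\label{rho}
\rho(x)=\lambda_f(x)\,\rho(f(x)).
\end{equation}

The \emph{height} of a component of $\Cu_x$ in a frame is the number of its arguments equal to $e_-$, minus the number equal to $e_+$. The vanishing of all components of height $\geq j$ depends only on the line $\R e_-$, because the stabilizer of this line preserves the flag $\R e_-\subset e_-^\perp$. We say that $\Cu_x$ is \emph{aligned} with $\R e_-$ if its components of height $\geq1$ vanish. The next lemma is an elementary case of the Hilbert--Mumford criterion.

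\begin{lemm}\label{align}
\begin{enumerate}
\item If $x_k\to x$ and $\rho(x_k)\to0$, then $\rho(x)=0$.
\item If $\Cu_x\neq0$ is aligned with two distinct lightlike lines, then $\rho(x)>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Up to a change of frame which preserves Euclidean norms, every frame has the form $(e^{-t}e_+,e_1,\dots,e_{n-2},e^te_-)$, with $t\geq0$ and $(e_+,\dots,e_-)$ adapted. Passing from the adapted frame to this one multiplies the components of height $j$ by $e^{jt}$. So in the situation of (1) there are adapted frames at $x_k$ in which the components of height $\geq0$ tend to $0$. In a limit frame at $x$, these components vanish. Letting $t\to+\infty$ gives $\rho(x)=0$.

Suppose now that $\rho(x)=0$. The same argument gives a lightlike line $\nu$ such that the components of height $\geq0$ vanish whenever $e_-\in\nu$. If $\Cu_x$ is aligned with a line $\ell\neq\nu$, take a frame with $e_-\in\nu$ and $e_+\in\ell$. In this frame the components of height $\leq-1$ vanish too, so $\Cu_x=0$. This proves (2).
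\end{proof}

\section{Actions of simple Lie groups on Hopf manifolds}\label{hopf}

We prove Proposition~\ref{examples} by adapting the construction of Frances \cite{Fr15}; see also \cite{CL}. Let $g_0$ be the standard flat metric of $\R^{p-2,q-2}$. On $\R^2\times\R^2\times\R^{p-2,q-2}$, with coordinates $(x,y,z)$, consider the metric of signature $(p,q)$
\[
g=2\,dx_1dy_1+2\,dx_2dy_2+(x_1dx_2-x_2dx_1)^2+g_0.
\]
Write the third term as $\sum k_{ij}(x)dx_idx_j$. Up to symmetries, the only non-zero component of the curvature tensor is
\[
R(\partial_{x_1},\partial_{x_2},\partial_{x_1},\partial_{x_2})=\pm\tfrac12\big(\partial_2^2k_{11}+\partial_1^2k_{22}-2\partial_1\partial_2k_{12}\big)=\pm3.
\]
Since $dx_1$ and $dx_2$ span an isotropic plane, the Ricci tensor is zero. So the Weyl tensor equals $R$ and vanishes nowhere.

The map $\delta(x,y,z)=(2x,8y,4z)$ satisfies $\delta^*g=16g$. Hence $[g]$ descends to $(\R^{p+q}\setminus\{0\})/\langle\delta\rangle\simeq\mathbb S^1\times\mathbb S^{p+q-1}$. The group $\SL(2,\R)\times\OO(p-2,q-2)$ acts by
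\[
(A,B)\cdot(x,y,z)=(Ax,{}^tA^{-1}y,Bz).
\]
This action preserves $g$ and commutes with $\delta$, so it descends to a conformal action on the quotient.

The element $A=\diag(2,\frac12)$ agrees with $\delta$ at the point $((1,0),0,0)$. In the quotient it therefore has a fixed point with distortion $1/4$. A connected non-compact simple subgroup of $\OO(p-2,q-2)$ contains a non-trivial $\R$-diagonalizable one-parameter subgroup, hence an element $B$ with $Bz=4z$ for some $z\neq0$. Then $B$ fixes the class of $(0,0,z)$, again with distortion $1/4$. The distortion at a fixed point is the same for all metrics of the conformal class, so these actions are uniformly essential. \qed

\section{Divergent sequences}\label{divergent}

We return to a compact Lorentzian manifold $M$. For a sequence $(f_k)$ we abbreviate $\alpha_{f_k},\beta_{f_k},\dots$ to $\alpha_k,\beta_k,\dots$

\subsection{Bounded derivatives on an open set}
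For local conformal maps, degeneration on an open set does not imply conformal flatness, because plane waves have homotheties which contract lightlike hypersurfaces; see \cite{Al,Fr12}. Compactness of $M$ rules this out.

\begin{prop}\label{fatou}
Let $f_k\to\infty$. If the functions $\alpha_k$ are uniformly bounded on an open set $U$, then $U$ is conformally flat.
\end{prop}

\begin{proof}
Fix $x\in U$. By Lemma~\ref{ode}(2), applied to short lightlike geodesics through $x$, the covectors $d_xu_k$ are bounded. If $\lambda_k(x)$ were bounded below along a subsequence, then by \eqref{svd} and \eqref{holonomy} the images of a point of $\pi^{-1}(x)$ would stay in a compact subset of $\mathcal B$. This contradicts $f_k\to\infty$, so $\lambda_k(x)\to0$. Passing to a subsequence, $f_k(x)\to y$ and $D_xf_k\to\Phi$. By \eqref{svd}, either $\Phi=0$, or its image is a lightlike line and its kernel is a lightlike hyperplane.

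If $n=3$, then $\Cu_x=\Phi^*\Cu_y=0$, since the Cotton tensor is skew-symmetric in two arguments. Let now $n\geq4$, and let $W$ be the Weyl tensor of type $(1,3)$. For a lightlike vector $\xi$, let $w(\xi)$ be the operator norm of the endomorphism $\zeta\mapsto W(\zeta,\xi)\xi$ of the Euclidean space $\xi^\perp/\R\xi$, and put $w(0)=0$. The function $w$ is continuous, homogeneous of degree $2$, and invariant:
\[
w(Df(\xi))=w(\xi)\qquad\text{for all }f\in\Conf(M,g).
\]
Assume that $W_x\neq0$. Then $w(\xi)>0$ for some lightlike $\xi\in T_xM$. Indeed, a curvature tensor $R$ with $g(R(\zeta,\xi)\xi,\zeta)=0$ on all degenerate planes has constant curvature \cite[Proposition~8.28]{ON}, and $W_x$ is trace-free. Since $w(\Phi(\xi))=w(\xi)$, the map $\Phi$ is non-zero, and $w$ does not vanish on its image $\nu\subset T_yM$.

Let $\gamma:\R\to M$ be the inextendible lightlike geodesic, parametrized by Riemannian arclength, with $\gamma(0)=x$ and $\gamma'(0)^\perp=\ker\Phi$. Say that $s\in\R$ is \emph{good} if $f_k(\gamma(s))\to y$, the sequence $D_{\gamma(s)}f_k$ is bounded, and each of its cluster values has image $\nu$ and kernel $\gamma'(s)^\perp$. Thus $0$ is good.

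First, we claim that there are $r,K>0$ such that, for every good $s$ and all $k$ large enough (depending on $s$),
\begin{equation}\label{uniformball}
\|Df_k\|,\ |du_k|,\ \|\nabla Df_k\|,\ \|\nabla du_k\|\leq K\quad\text{on }B(\gamma(s),r).
\end{equation}
There are $c,r_0>0$ such that any lightlike geodesic with a tangent line close enough to $\nu$ satisfies $w(\zeta)\geq c|\zeta|^2$ for all its tangent vectors $\zeta$, up to length $r_0$ on either side. Let $\xi$ be a unit lightlike vector at $\gamma(s)$, not proportional to $\gamma'(s)$. Let $\eta$ be the affinely parametrized geodesic with $\eta'(0)=\xi$. It satisfies $|\eta'|\leq2$ on an interval around $0$ which depends only on $M$. Since $\xi\notin\gamma'(s)^\perp$, the line $\R Df_k(\xi)$ tends to $\nu$. So for large $k$,
\[
c\,|Df_k(\eta')|^2\leq w(Df_k(\eta'))=w(\eta')\leq C
\]
on this interval, as long as $f_k\circ\eta$ has not run a length $r_0$. Hence $|Df_k(\eta')|$ has a uniform bound on a uniform interval around $0$, and Lemma~\ref{ode}(2) bounds $|du_k(\xi)|$. Apply this to a basis of such vectors $\xi$, having fixed coordinates in an adapted frame with $e_-=\gamma'(s)$. We obtain bounds for $Df_k$ and $du_k$ at $\gamma(s)$ which do not depend on $s$. Lemma~\ref{ode}(1) now gives \eqref{uniformball}.

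Second, if $s$ is good and $|s'-s|<r$, then $s'$ is good. Indeed, by \eqref{uniformball}, every subsequence has a further subsequence along which $f_k\to\Psi$ in $C^1$ and $du_k\to\theta$ in $C^0$ on $B(\gamma(s),r)$. Reparametrize $\gamma$ affinely in this ball, with velocity $\dot\gamma$. Passing to the limit in \eqref{law1}, we get for every parallel field $Y$ along $\gamma$
\[
\tfrac{D}{dt}\,D\Psi(Y)=D\Psi\big(\theta(\dot\gamma)Y+\theta(Y)\dot\gamma-g(\dot\gamma,Y)\theta^\sharp\big).
\]
Taking $Y=\dot\gamma$ shows that $D\Psi(\dot\gamma)$ remains zero, so $\Psi\circ\gamma\equiv y$. Taking $Y\perp\dot\gamma$ then shows that $D\Psi$ remains zero on $\dot\gamma^\perp$. Finally, the matrix $J$ of $D\Psi$ in a parallel frame solves an equation $J'=JN(t)$, so its image remains $\nu$. This proves that $s'$ is good. Consequently every real number is good.

Third, cover the closure of $\gamma(\R)$ by finitely many balls $B(\gamma(s_i),r/2)$. By \eqref{uniformball}, the maps $f_k$ are equicontinuous on this compact set. They converge to $y$ on a dense subset of it, hence uniformly. So for large $k$ the lightlike curve $f_k\circ\gamma$, which has infinite length, lies in an arbitrarily small neighborhood of $y$. This is impossible: near $y$ there is a bounded function $t$ with $|dt(\zeta)|\geq c|\zeta|$ for all lightlike $\zeta$. Therefore $W_x=0$.
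\end{proof}

\subsection{Bounded derivatives at a point}
A bound on $Df_k$ at one point need not persist on a neighborhood of that point. It does persist on a cone.

\begin{prop}\label{blowup}
If $f_k\to\infty$, then $\alpha_k\to\infty$ and $\beta_k\to0$ uniformly on compact subsets of $\Omega$.
\end{prop}

\begin{proof}
We claim that if $x_k\to x$, $f_k(x_k)\to y$ and $\alpha_k(x_k)$ is bounded, then neither $x$ nor $y$ lies in $\Omega$. The proposition follows by applying this to subsequences of $(f_k)$ and of $(f_k^{-1})$.

Write $f_k(b_k)=b_k'\cdot L_k\tau_{a_k}$ at $x_k$, as in \eqref{holonomy}. Passing to a subsequence, we may assume that $b_k\to b$, that $a_k=|a_k|v_k$ for unit vectors $v_k\to v$, and that $\epsilon q(a_k)\geq0$ for a fixed sign $\epsilon$. Choose a vector $z$ with $\langle v,z\rangle>0$ and $\epsilon q(z)>0$. On a thin open cone around $z$, the hypotheses of Lemma~\ref{cone} hold for $a_k$, for all large $k$ and with a fixed $c$. Since $L_k$ is bounded, so is $D(L_k\tau_{a_k})$ on this cone.

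Let $\mathcal C$ be the part of the cone where $|\cdot|<\varepsilon$, with $\varepsilon$ small. By Lemma~\ref{develop}, the functions $\alpha_k$ are uniformly bounded on $E_{b_k}(\mathcal C)$. Moreover, this set lies in $B(x_k,C\varepsilon)$, and its image under $f_k$ lies in $B(f_k(x_k),C\varepsilon)$. As $E_{b_k}\to E_b$ smoothly near $0$, the sets $E_{b_k}(\mathcal C)$ contain a common non-empty open set $U$ for large $k$. By Proposition~\ref{fatou}, $U$ is conformally flat, and so is $f_k(U)$. Since $\varepsilon$ is arbitrary, $x$ and $y$ lie in the closure of the flat locus.
\end{proof}

\subsection{Normal form}
When $\alpha_f(x)>\beta_f(x)$, we use the frame \eqref{svd} at $x$ to define
\[
m_f(x)=\max\big(|du_f(e_-)|,\ |du_f(e_+)|/\alpha_f(x)\big).
\]
In the notation of \eqref{holonomy}, $m_f(x)=2\max(|a_+|,|a_-|/\alpha)$. Since $u_{f^{-1}}=-u_f\circ f^{-1}$, passing to the inverse exchanges the two terms. Thus $m_{f^{-1}}(f(x))=m_f(x)$.

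\begin{prop}\label{poles}
If $f_k\to\infty$ and $x_k\to x\in\Omega$, then $m_k(x_k)$ is bounded for large $k$.
\end{prop}

\begin{proof}
By Proposition~\ref{blowup}, $\alpha_k(x_k)\to\infty$ and $\beta_k(x_k)\to0$. Suppose that $m_k(x_k)\to\infty$ along a subsequence. Using only these three limits, we shall find points $x_k'$ such that
\[
d(x_k,x_k')\to0,\qquad d(f_k(x_k),f_k(x_k'))\to0,\qquad\min\big(\alpha_k(x_k'),\,1/\beta_k(x_k')\big)\leq C.
\]
This will contradict Proposition~\ref{blowup}. The three limits and the desired conclusion are unchanged when $(f_k,x_k)$ is replaced by $(f_k^{-1},f_k(x_k))$. Dropping the index $k$, we may therefore assume that $N=|a_+|\geq|a_-|/\alpha$, and that $N\to\infty$.

Conjugating $L\tau_a$ by the dilation of ratio $N$ gives
\[
p=L\tau_{a/N}=\tau_{ce_-}\circ L\tau_A\circ\tau_{\epsilon e_+},\qquad \epsilon=\pm1,\quad A\in\R^{n-2},\quad|c|\leq1.
\]
It suffices to find a curve $\gamma$ starting at $0$ such that $\gamma$ and $p\circ\gamma$ have bounded lengths, and such that $Dp$ or its inverse is bounded at the endpoint. Indeed, Lemma~\ref{develop} then applies to $\gamma/N$ and gives $x_k'$. In both cases below, the image of $\gamma$ under $L\tau_A\circ\tau_{\epsilon e_+}$ has length at most $\sqrt\beta$, which tends to $0$. Near $0$ the maps $\tau_{ce_-}$ are uniformly bi-Lipschitz, so we may ignore this last factor.

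\emph{First case: $|A|\leq\sqrt\alpha$.} By \eqref{dtau}, with $\Delta=1-2\epsilon s$,
\[
\tau_{\epsilon e_+}(se_-)=\frac{s}{\Delta}\,e_-,\qquad D_{se_-}\tau_{\epsilon e_+}=\diag(1,\Delta^{-1},\dots,\Delta^{-1},\Delta^{-2}).
\]
Let $\gamma$ be the segment $[0,se_-]$, where $s$ is chosen so that $\Delta=\sqrt\beta$. Then $|s|\leq\frac12$, and $s'=s/\Delta$ satisfies $|s'|\leq1/(2\sqrt\beta)$. The map $\tau_A$ fixes $\R e_-$ pointwise, so the image of $\gamma$ is the segment $[0,\beta s'e_-]$, of length at most $\sqrt\beta$. Again by \eqref{dtau}, $D_{s'e_-}\tau_A=R_{2s'A}$, where
\[
R_v(\zeta)=\zeta+\langle e_-,\zeta\rangle v-\langle v,\zeta\rangle e_--\tfrac12|v|^2\langle e_-,\zeta\rangle e_-\qquad(v\in\R^{n-2}).
\]
One checks that $LR_v=R_{\lambda v/\alpha}L$. The derivative at the endpoint of $\gamma$ is therefore
\[
R_v\circ\diag(\alpha,\sqrt\alpha,\dots,\sqrt\alpha,1),\qquad\text{with }|v|=2|s'||A|\lambda/\alpha\leq|A|/\sqrt\alpha\leq1.
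\]
Its inverse is bounded.

\emph{Second case: $|A|\geq\sqrt\alpha$.} Put $e=A/|A|$ and $s_1=\sqrt\alpha/|A|\leq1$, and let
\[
\gamma(s)=\tau_{\epsilon e_+}^{-1}(se)=se-\epsilon s^2e_+,\qquad0\leq s\leq s_1.
\]
This curve has bounded length, and $D\tau_{\epsilon e_+}$ is bounded along it. We have
\[
\tau_A(se)=\frac{s}{1+s|A|}\,e,\qquad D_{se}\tau_A=\frac{\operatorname{Id}}{(1+s|A|)^2}.
\]
So the image of $\gamma$ has length at most $\lambda/|A|\leq\sqrt\beta$. The derivative at the endpoint has norm at most $C\alpha/(1+\sqrt\alpha)^2\leq C$.
\end{proof}

\begin{cor}\label{normal}
Let $f_k\to\infty$, and let $Q\subset\Omega$ be compact. There is a compact set $\mathcal K\subset\mathcal B$ such that, for all large $k$ and all $x\in Q$, we can write
\[
f_k(b)=b'\cdot L\tau_A,\qquad b,b'\in\mathcal K,\quad\pi(b)=x,\quad A\in\R^{n-2}.
\]
Here $L$ and the linear frames underlying $b,b'$ are those of \eqref{svd}.
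\end{cor}

\begin{proof}
In \eqref{holonomy} we have $L\tau_a=\tau_{(a_-/\alpha)e_-}\circ L\tau_{a_0}\circ\tau_{a_+e_+}$. By Proposition~\ref{poles} the two outer factors are uniformly bounded. We absorb them into $b'$ and $b$, which does not change the underlying linear frames.
\end{proof}

\section{Limit line fields}\label{fields}

\begin{prop}\label{holder}
Let $f_k\to\infty$. Along a subsequence, the line fields $\ell_{f_k}$ converge uniformly on compact subsets of $\Omega$ to a continuous lightlike line field $\ell$. Moreover, $\Cu_x$ is aligned with $\ell(x)$ for every $x\in\Omega$.
\end{prop}

\begin{proof}
We work in a small relatively compact coordinate box in $\Omega$, with $f=f_k$ and $k$ large. There $\beta\leq1$ and $m_f\leq C$, by Propositions~\ref{blowup} and~\ref{poles}. Let $V=f^*T$, which is a smooth timelike vector field on the box once a sign is chosen, and let $X=X_k=V/|V|$. In the frame \eqref{svd}, with a suitable sign,
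\[
V=\tfrac1{\sqrt2}\big(\alpha^{-1}e_++\beta^{-1}e_-\big).
\]
Hence $|V|\geq1/(\sqrt2\beta)$ and $|du(V)|\leq C/\beta$. The angle between $\R X$ and $\ell_f$ is at most $\beta/\alpha$, which tends to $0$. So for the first assertion it is enough to show that the line fields $\R X_k$ are equicontinuous.

First, we claim that
\begin{equation}\label{horizontal}
|\nabla_YX|\leq C|Y|\qquad\text{whenever }g(X,Y)=0,
\end{equation}
with $C$ independent of $k$. For such a vector $Y$, $Df(Y)$ is orthogonal to $T$, so $|Df(Y)|^2=\lambda^2g(Y,Y)\leq\lambda^2|Y|^2$. Thus $\zeta=\nabla_{Df(Y)}T$ satisfies $|\zeta|\leq C\lambda|Y|$. Differentiating $Df(V)=T\circ f$ and using \eqref{law1}, we get
\[
\nabla_YV+du(Y)V+du(V)Y=(Df)^{-1}(\zeta)=\sqrt2\,\zeta_-V+\frac{\zeta_+-\zeta_-}{\alpha}\,e_++\frac{\zeta_0}{\lambda}.
\]
Since $\alpha\geq\lambda$, the last two terms have norm at most $C|Y|$. So $\nabla_YV$ is within $C|Y|/\beta$ of $\R V$, and $\nabla_YX$ is within $C|Y|$ of $\R X$. As $|X|=1$, the component of $\nabla_YX$ along $X$ is also at most $C|Y|$. This proves \eqref{horizontal}.

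Second, we deduce a bound in the remaining direction from the fact that solutions of a scalar differential equation do not cross. Choose the coordinates $(t,\xi)\in\R\times\R^{n-1}$ so that $\partial_t$ is timelike. The orthogonal of a causal vector is transverse to $\partial_t$, and the unit causal vectors form a compact set. So $X_k^\perp$ has an equation $dt=\phi_k\cdot d\xi$, where the functions $\phi_k$, with values in $\R^{n-1}$, are uniformly bounded. By \eqref{horizontal} they are uniformly Lipschitz along curves tangent to $X_k^\perp$.

Take two points $(t_1,\xi)$ and $(t_2,\xi)$ of a smaller box, with $d=t_2-t_1>0$ small, and a unit vector $e\in\R^{n-1}$. Let $t_i(s)$ be the solution of
\[
t'(s)=\phi_k(t(s),\xi+se)\cdot e,\qquad t(0)=t_i.
\]
These solutions exist on a fixed interval around $0$. They define curves tangent to $X_k^\perp$, so $|t_i''|\leq C$. They do not cross, so $\delta=t_2(\cdot)-t_1(\cdot)$ satisfies $0\leq\delta(s)\leq d+s\delta'(0)+Cs^2$. Taking $s=\pm\sqrt d$ gives $|\delta'(0)|\leq C\sqrt d$. Since $e$ is arbitrary,
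\[
|\phi_k(t_2,\xi)-\phi_k(t_1,\xi)|\leq C\sqrt d.
\]
Any two points at small distance $d$ are joined by a curve tangent to $X_k^\perp$ followed by a segment tangent to $\partial_t$, both of length at most $Cd$. Hence the $\phi_k$ are uniformly $\frac12$-H\"older. Ascoli's theorem and a diagonal argument give the first assertion.

Finally, let $D\subset\Omega$ be a closed ball. By \eqref{volume} there are $y_k\in D$ with $\lambda_k(y_k)$ bounded. By \eqref{curv}, the components of $\Cu_{y_k}$ of height $\geq1$ in the frame \eqref{svd} are at most $C\lambda_k(y_k)^{\kappa-1}\beta_k(y_k)$, which tends to $0$. So $\Cu$ is aligned with $\ell$ at any cluster point of $(y_k)$. Alignment thus holds on a dense subset of $\Omega$, and everywhere on $\Omega$ by continuity.
\end{proof}

Let $G$ be a closed subgroup of $\Conf(M,g)$. We call \emph{limit fields} of $G$ the line fields on $\Omega$ that Proposition~\ref{holder} associates with divergent sequences of $G$. The \emph{parabolic locus} of $G$ is
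\[
Z=\{x\in\Omega:\ \ell(x)=\ell'(x)\text{ for all limit fields }\ell,\ell'\text{ of }G\}.
\]
It is closed in $\Omega$. We saw that $\ell=\lim\R f_k^*T$, and $(f_kh^{-1})^*T=h_*(f_k^*T)$ for $h\in G$. So $G$ permutes its limit fields. It therefore preserves $Z$, together with the common value of the limit fields along $Z$.

\section{Conformal flatness}\label{flatness}

In this section $G$ is a closed subgroup of $\Conf(M,g)$, with parabolic locus $Z$.

\subsection{Degeneration of the distortion}
The key point is that, inside $\Omega$, the distortion can tend to zero only on $Z$.

\begin{prop}\label{key}
Let $f_k\in G$ and $x_k\to x\in\Omega$. If $\lambda_{f_k}(x_k)\to0$, then $x\in Z$.
\end{prop}

\begin{proof}
The sequence $(f_k)$ diverges, and we may assume that it has a limit field $\ell$. Suppose that $x\notin Z$. Then some sequence $h_k\to\infty$ of $G$ has a limit field $\ell'$ with $\ell'(x)\neq\ell(x)$. Let $U$ be a relatively compact open neighborhood of $x$ in $\Omega$ on which $\ell\neq\ell'$. By Proposition~\ref{holder} and Lemma~\ref{align}(2),
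\begin{equation}\label{dense}
\rho>0\text{ on a dense subset of }U.
\end{equation}

First, we use $(f_k)$ to find a hypersurface on which $\rho$ vanishes. Write $f_k(b_k)=b_k'\cdot L_k\tau_{A_k}$ at $x_k$, as in Corollary~\ref{normal}. We may assume that $b_k\to b$, and that $A_k=|A_k|v_k$ for unit vectors $v_k\to v$ of $\R^{n-2}$. Let $H$ be the hyperplane $\{z_+=0\}$, and for small $\varepsilon$ let
\[
\mathcal C=\{z\in H:\ \langle v,z\rangle>|z|/2,\ |z|<\varepsilon\}.
\]
This is a non-empty open subset of $H$, on which $q(z)=|z_0|^2\geq|z|^2/4$. So for large $k$, Lemma~\ref{cone} applies to $A_k$ and every $z\in\mathcal C$, with a fixed constant. The map $\tau_{A_k}$ preserves $H$, and the restriction of $L_k$ to $H$ has norm $\lambda_{f_k}(x_k)$. Hence $L_k\tau_{A_k}$ maps $[0,z]$ to a curve of length at most $C\lambda_{f_k}(x_k)$, and its distortion at $z$ is at most $\lambda_{f_k}(x_k)$. By Lemma~\ref{develop} and \eqref{rho},
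\[
\rho(E_{b_k}(z))\leq C\lambda_{f_k}(E_{b_k}(z))\leq C\lambda_{f_k}(x_k)\longrightarrow0.
\]
By Lemma~\ref{align}(1), $\rho$ vanishes on $\Sigma=E_b(\mathcal C)$. Now $D_0E_b(H)=\ell(x)^\perp$, and the only lightlike line in this hyperplane is $\ell(x)$. So if $\varepsilon$ is small, $\Sigma$ is a smooth hypersurface of $U$ transverse to $\ell'$.

Second, we use $(h_k)$ to move off $\Sigma$. For $y\in U$ and large $k$, write $h_k(\tilde b)=\tilde b'\cdot L\tau_A$ at $y$, as in Corollary~\ref{normal}. Consider the curve
\[
\sigma_{k,y}(s)=E_{\tilde b}(se_-),\qquad|s|\leq r,
\]
where $r>0$ is small and independent of $k$ and $y$. These curves are uniformly bounded in $C^2$, and $\sigma_{k,y}'(0)$ is a unit vector of $\ell_{h_k}(y)$. Since $L\tau_A(se_-)=\beta se_-$, Lemma~\ref{develop} and Proposition~\ref{blowup} show that the length of $h_k\circ\sigma_{k,y}$ tends to $0$, uniformly in $y$.

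Fix a point of $\Sigma$. Since $\ell_{h_k}\to\ell'$ uniformly on $U$, and $\ell'$ is transverse to $\Sigma$, this point has a neighborhood $U'\subset U$ such that $\sigma_{k,y}$ meets $\Sigma$ for all $y\in U'$ and all large $k$. By \eqref{dense} and Lemma~\ref{align}(1), $U'$ contains a closed ball $D$ on which $\rho$ has a positive lower bound. By \eqref{volume} there are $y_k\in D$ with $\lambda_{h_k}(y_k)$ bounded. Let $z_k$ be a point where $\sigma_{k,y_k}$ meets $\Sigma$. Using \eqref{rho}, we get
\[
\rho(h_k(y_k))\geq c>0,\qquad\rho(h_k(z_k))=0,\qquad d(h_k(y_k),h_k(z_k))\to0.
\]
As $M$ is compact, we may assume that $h_k(y_k)$ and $h_k(z_k)$ converge to a point $y_\infty$. Then $\rho(y_\infty)\geq c$ by upper semicontinuity, while $\rho(y_\infty)=0$ by Lemma~\ref{align}(1). This is a contradiction.
\end{proof}

\subsection{Lyapunov exponents}
Let $S\subset G$ be compact. On the compact space $S^\Z\times M$, consider the homeomorphism
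\[
F\big((s_j)_j,x\big)=\big((s_{j+1})_j,s_0(x)\big)
\]
and the linear cocycle $D_xs_0$ over it. Let $\mu$ be an ergodic $F$-invariant probability measure. By \eqref{svd}, the Lyapunov exponents of $\mu$ have the form
\[
\chi+\vartheta,\ \chi,\dots,\chi,\ \chi-\vartheta,\qquad\text{where }\vartheta\geq0\text{ and }\chi=\int u_{s_0}(x)\,d\mu.
\]

\begin{prop}\label{exponents}
If $\mu(S^\Z\times\Omega)>0$, then $\chi=0$. If $\mu(S^\Z\times Z)>0$, then $\vartheta=0$ as well.
\end{prop}

\begin{proof}
Both sets are invariant, so each has measure $0$ or $1$. Assume that the first has measure $1$. Let $((s_j),x)$ be a $\mu$-typical point, and put
\[
f_k=s_{k-1}\cdots s_0,\qquad h_k=s_{-k}^{-1}\cdots s_{-1}^{-1}.
\]

Suppose that $\vartheta>0$. Then both sequences diverge in $G$. By Oseledets' theorem \cite{Os,Ru}, the most contracted line $\ell_{f_k}(x)$ converges to the Oseledets line of exponent $\chi-\vartheta$, and $\ell_{h_k}(x)$ converges to that of exponent $\chi+\vartheta$. These lines are distinct. By Proposition~\ref{holder} they are the values at $x$ of two limit fields, so $x\notin Z$. This proves the second assertion.

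Suppose that $\chi\neq0$. Along one of the two sequences, the distortion at $x$ then tends to $0$ exponentially. By Proposition~\ref{key}, $x\in Z$, and so $\vartheta=0$. Along the same sequence, the norm of the derivative at $x$ therefore tends to $0$. This contradicts Proposition~\ref{blowup}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We take $G=\Conf(M,g)$. The second assertion of the theorem is Proposition~\ref{exponents} with $S=\{f\}$.

For the first, assume that the flat locus is empty, so that $\Omega=M$. Let $S\subset G$ be compact and let $\varepsilon>0$. We may assume that $S$ is symmetric. We claim that
\begin{equation}\label{sublinear}
\limsup_{k\to\infty}\ \frac1k\,\max_{f\in S^k}\ \max_{x\in M}\ u_f(x)\leq0.
\end{equation}
Indeed, since $u_{fs}=u_f\circ s+u_s$, the numbers $u_f(x)$ with $f\in S^k$ are the Birkhoff sums of length $k$ of the continuous function $u_{s_0}(x)$ under $F$. If \eqref{sublinear} failed, a limit of empirical measures would be an invariant measure giving this function a positive integral. One of its ergodic components would have $\chi>0$, contradicting Proposition~\ref{exponents}.

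Now put
\[
\varphi(x)=\sup_{k\geq0}\ \max_{f\in S^k}\ \big(u_f(x)-k\varepsilon/2\big).
\]
By \eqref{sublinear}, only finitely many values of $k$ contribute, so $\varphi$ is continuous. Considering the products $fs$, we find
\[
u_s+\varphi\circ s-\varphi\leq\varepsilon/2\qquad\text{for all }s\in S.
\]
Let $\psi$ be a smooth function with $|\psi-\varphi|\leq\varepsilon/4$. For the metric $e^{2\psi}g$, the logarithm of the distortion of $s$ is $u_s+\psi\circ s-\psi$, which is at most $\varepsilon$. The same bound for $s^{-1}$ shows that it is at least $-\varepsilon$. So all the elements of $S$ are $\varepsilon$-isometries of $e^{2\psi}g$, and $G$ is not uniformly essential. \qed

\subsection{Proof of Theorem~\ref{second}}
Here $\Omega=M$, so assertion (1) follows from Proposition~\ref{blowup}.

Assume that the distortions of $G$ are not uniformly bounded. Since $\lambda_{f^{-1}}\circ f=1/\lambda_f$, there are $f_k\in G$ and $x_k\to x$ with $\lambda_{f_k}(x_k)\to0$. By Proposition~\ref{key}, the parabolic locus $Z$ is non-empty. We saw in Section~\ref{fields} that it is compact and $G$-invariant, and that it carries an invariant continuous lightlike line field.

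Let $S\subset G$ be compact, and enlarge it so that it is symmetric and contains the identity. Put $R_k=\max_{f\in S^k}\max_{x\in Z}\|D_xf\|$. For a continuous linear cocycle over a homeomorphism of a compact metric space, the uniform exponential growth rate of the norm is the supremum of the top Lyapunov exponents of the ergodic measures \cite{Sc}. By Proposition~\ref{exponents}, all the exponents on $S^\Z\times Z$ vanish. Hence $\log R_k=o(k)$. As $S$ is symmetric and $Z$ is invariant, we also have $\|(D_xf)^{-1}\|\leq R_k$ for $f\in S^k$ and $x\in Z$. This gives the stated estimate.

Finally, let $\Gamma\subset G$ be a discrete subgroup generated by such a set $S$, now finite. Fix $x\in Z$, and choose a Riemannian orthonormal basis at each point of $M$. For $f\in S^k$, the matrix of $D_xf$ and its inverse have norm at most $R_k$. The matrices of norm at most $R_k$ can be divided into at most $CR_k^{2n^2}$ classes of diameter at most $1/R_k$. If $D_xf$ and $D_xh$ lie in the same class, with $f,h\in S^k$, then the derivative of $fh^{-1}$ at $h(x)$ has norm at most $2$. By (1), $fh^{-1}$ belongs to a fixed finite subset of $\Gamma$. Therefore $\#S^k\leq CR_k^{2n^2}=e^{o(k)}$. \qed

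\end{document}
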